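\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Dep}{Dep}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem \ref{thm:colour}}
\newtheorem*{thmB}{Theorem \ref{thm:structure}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Cutting Elementary Polytopes and Kalai's Colouring Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove Kalai's conjecture that the graph of a $d$-polytope with $g_2=0$
  is $(d+1)$-colourable. The tool is an operation that undoes, and
  generalises, the pseudo-stacking of Paffenholz and Werner. We show that it
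  cuts every such polytope, in any dimension, into iterated pyramids over
  $3$-polytopes and over hypersimplices. The proof uses infinitesimal
  rigidity and, in the last step, the four colour theorem.
\end{abstract}

\maketitle

\section{Introduction}

By the four colour theorem \cite{AH,RSST}, the graph of every $3$-polytope is
$4$-colourable. For $d\ge4$ no bound holds for all $d$-polytopes, since cyclic
polytopes have complete graphs. However, $3$-polytopes have a further special
property: once their $2$-faces are triangulated, they have exactly as many
edges as are needed for rigidity. The $d$-polytopes with this property are
called \emph{elementary} \cite{K94}. Kalai conjectured that the four colour
theorem extends to them, with $d+1$ colours (see \cite{K15}).

In this paper we prove the conjecture.

\begin{thmA}
  The graph of every elementary $d$-polytope is $(d+1)$-colourable.
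\end{thmA}

It is a consequence of the following result (the terms are defined below).

\begin{thmB}
  A $d$-polytope, $d\ge4$, is elementary if and only if repeated cuts along
  sections divide it into iterated pyramids over $3$-polytopes and iterated
  pyramids over hypersimplices.
\end{thmB}

The starting point is the pseudo-stacking operation of Paffenholz and Werner
\cite{PW}. They place a new vertex beyond a simplex facet, but \emph{on} the
hyperplanes of some adjacent facets. This preserves $g_2$, while the boundary
of the old simplex facet partly disappears into larger faces. We search for
such hidden simplices, which we call sections, and allow arbitrary polytopes on
both sides of them. Colourings can always be glued along a section, so the work
lies in determining the elementary polytopes that have none.

\subsection{General preliminaries}

Let $P\subset\R^d$ be a $d$-polytope with vertex set $V$. We refer to \cite{Z}
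for standard notions, and often identify a face with its vertex set. The
smallest face containing a set $Z$ is denoted by $\varphi(Z)$, and $\Dep(Z)$ is
the space of affine dependencies of $Z$. A set is \emph{spanning} if it
affinely spans the ambient space. A $4$-polytope is \emph{$2$-simplicial} if
all its $2$-faces are triangles, and \emph{$2$-simple} if each edge lies in
exactly three facets.

\begin{definition}
  For vertices $x,y$ we write $x\approx y$ if $\dim\varphi(x,y)\le2$, and we
  put $N[v]=\{x\in V\mid x\approx v\}$. A \emph{clique} is a set of vertices
  any two of which are related by $\approx$.
\end{definition}

A \emph{framework} is a finite point set together with a set of segments, its
\emph{bars}. A \emph{load} assigns a force to each point. All loads are assumed
to be in equilibrium, that is, to do no work against any infinitesimal
isometry. We need two examples. The load of a pair $xy$ has the force $y-x$ at
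$x$ and the force $x-y$ at $y$. For $\alpha\in\Dep(Z)$ and $n\in\R^d$, the load
$\alpha\otimes n$ has the force $\alpha_zn$ at $z\in Z$.

A \emph{resolution} of a load expresses it as a linear combination of the loads
of bars. The bars with nonzero coefficient form its \emph{support}. A framework
is \emph{rigid} if every load has a resolution, and \emph{independent} if the
loads of its bars are linearly independent. A \emph{bracing} of $P$ is a
framework consisting of the edges of $P$ and the diagonals of a triangulation
of each $2$-face. We use the following standard facts \cite{AR,W83,W84,K87}.

\begin{enumerate}
\item[(R1)] A rigid framework that is not spanning is a complete graph on
  affinely independent points. A spanning rigid framework on $m$ points has at
  least $dm-\binom{d+1}2$ bars, and the bars at each point span $\R^d$. An
  independent framework on $m\ge d$ points has at most $dm-\binom{d+1}2$ bars,
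  with equality if and only if it is rigid.
\item[(R2)] Suppose that one point of a framework in $\R^d$ is joined to all
  others. Then the framework is rigid if and only if its projection from that
  point is rigid in $\R^{d-1}$.
\item[(R3)] (Whiteley \cite{W84}) For $d\ge3$, every bracing of a $d$-polytope
  is rigid.
\end{enumerate}

A triangulated convex polygon is rigid in its plane, so (R3) also holds for
$d=2$.

\subsection{Elementary polytopes}

A bracing has $f_1+f_{02}-3f_2$ bars, where $f_{ij}$ counts incident pairs of an
$i$-face and a $j$-face. Hence
\[
  g_2(P)=f_1+f_{02}-3f_2-df_0+\binom{d+1}2
\]
is nonnegative, as Kalai \cite{K87} observed. The polytope is \emph{elementary}
if $g_2(P)=0$, that is, if its bracings are independent. In that case each load
has exactly one resolution in a given bracing, and we speak of \emph{the
support of the load}. If a load on the vertices of a face $F$ has all forces
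parallel to $F$, then its support lies in $F$, by (R3).

All $3$-polytopes are elementary, and so are all faces of elementary polytopes
and all pyramids over them. For $d=4$ the Euler relations give
$g_2=f_{03}-3f_0-3f_3+10$, so in this dimension the class is closed under
polarity.

For $d\ge4$ the simplicial elementary polytopes are the stacked ones
\cite{B,Wa,K87}, and these are $(d+1)$-colourable. Simple polytopes satisfy the
conjecture because their graphs are $d$-regular. In general, (R1) and greedy
colouring give $2d$ colours, and we know of no better earlier bound. The class
is much larger than these cases suggest. It contains infinitely many
$2$-simplicial $2$-simple $4$-polytopes \cite{PW}, and it is closed under the
merging operation of Novik and Zheng \cite{NZ}. Kalai's survey \cite{K94} gives
more background.

Our method of comparing two resolutions of the same load comes from Kalai's
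treatment of the simplicial case \cite{K87}. There the star of a vertex is
rigid. For general polytopes it is not, and this is the reason for the
following examples.

\begin{definition}
  Let $m\ge4$. A \emph{hypersimplex} of dimension $m$ is a polytope that is
  projectively equivalent to the convex hull of points $v_{ab}$,
  $0\le a<b\le m$, one from the relative interior of each edge of an
  $m$-simplex. A polytope is \emph{basic} if it is an $r$-fold pyramid,
  $r\ge0$, over a $3$-polytope or over a hypersimplex.
\end{definition}

We set $v_{ba}=v_{ab}$. A hypersimplex arises from the simplex by cutting off
each corner $a$ with the hyperplane through the points $v_{ab}$. It has $m+1$
simplex facets, and $m+1$ non-simplex facets, which lie in the facets of the
original simplex. Its edges are the segments $v_{ab}v_{ac}$ and its $2$-faces
are triangles. It has $(m-1)\binom{m+1}2$ edges, so $g_2=0$. Thus all basic
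polytopes are elementary.

\section{General Tools}

This section has three parts. We first define the cutting operation. Then we
show that in an elementary polytope it is enough to find a suitable clique in
order to cut. The last part studies the rigid subsets of the vertex set.
Throughout, $P$ is a $d$-polytope with $d\ge4$.

\subsection{Sections}

\begin{definition}
  A \emph{section} of $P$ is a set $T$ of $d$ vertices such that $\aff T$ is a
  hyperplane that meets the interior of $P$, and $P\cap\aff T=\conv T$.
  \emph{Cutting along $T$} produces the two polytopes $P_1,P_2$ into which this
  hyperplane divides $P$.
\end{definition}

If $P_2$ is a simplex, then $P$ is a pseudo-stacking of $P_1$ above $\conv T$,
with the new vertex beyond no other facet.

\begin{proposition}\label{prop:cut}
  Let $T$ be a section, and let $V_i$ be the vertex set of $P_i$.
  \begin{enumerate}
  \item $V_1\cup V_2=V$ and $V_1\cap V_2=T$. Every edge of $P$ is an edge of
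    $P_1$ or of $P_2$.
  \item If $x\approx y$ in $P_i$, then $x\approx y$ in $P$. In particular, $T$
    is a clique.
  \item $g_2(P)=g_2(P_1)+g_2(P_2)$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  The faces of $P_i$ are the faces of $\conv T$ and the intersections of faces
  of $P$ with a closed half-space. Each $k$-face of $\conv T$ is the
  intersection of $\aff T$ with a face of $P$ of dimension $k$ or $k+1$. This
  gives (1) and (2). It also shows that the union of a bracing of $P_1$ and a
  bracing of $P_2$ is a bracing of $P$. The two have exactly the complete graph
  on $T$ in common, and counting bars gives (3).
\end{proof}

\subsection{Stars and cliques}

From now on $P$ is elementary.

\begin{lemma}\label{lem:star}
  Let $F$ be a face of dimension $k$, where $0\le k\le d-4$. Consider a load on
  vertices $x$ that satisfy $\dim\varphi(F\cup x)\le k+2$. In any bracing, each
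  bar of its support lies in a $(k+3)$-face containing $F$. In particular, the
  support of a load on $N[v]$ lies in the $3$-faces containing $v$.
\end{lemma}

\begin{proof}
  Call a pair of vertices \emph{good} if it lies in a $(k+3)$-face containing
  $F$. The load of a good pair is resolved inside such a face, so it suffices
  to resolve the given load by good pairs.

  Choose an affine basis of $F$ among its vertices, and one vertex outside $F$
  from each $(k+1)$-face containing $F$. Let $B$ be the set of all these
  points. The good pairs in $B$ form an iterated cone over a framework that
  contains a bracing of the quotient $P/F$. So they form a rigid framework, by
  (R2) and (R3). If $\dim\varphi(F\cup x)\le k+2$, then the $(k+3)$-faces
  containing $F\cup x$ together span $\R^d$, and each is spanned by its points
  in $B$. Hence $x$ forms good pairs with a spanning subset of $B$, and adding
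  $x$ preserves rigidity.
\end{proof}

\begin{lemma}\label{lem:clique}
  Every clique $T$ satisfies $\dim\varphi(T)\le|T|$. A clique of $d$ affinely
  independent vertices lies in a facet or is a section.
\end{lemma}

\begin{proof}
  We use induction on $|T|$, and may assume that $T$ is affinely independent
  and $|T|\ge3$. Suppose that the first claim fails. Replacing $P$ by
  $\varphi(T)$, we have $\varphi(T)=P$ and $d\ge|T|+1$. Write
  $T=\sigma\cup\{x,y\}$ and $F=\varphi(\sigma)$. By induction,
  \[
    |\sigma|-1\le\dim F\le|\sigma|\le d-3,
  \]
  and $\varphi(F\cup x)$ and $\varphi(F\cup y)$ have dimension at most
  $|\sigma|+1$.

  If $\dim F\le d-4$, take a bracing with the bar $xy$. This bar is the support
  of its own load. By Lemma~\ref{lem:star} it lies in a proper face containing
  $F$, a contradiction.

  Otherwise $\dim F=|\sigma|=d-3$. Then $F$ is not a simplex, so there is a
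  nonzero $\alpha\in\Dep(F)$. We claim that only three ridges contain $F$. For
  each such ridge $R_i$ choose a vector $n_i$ parallel to $R_i$ but not to $F$.
  The support of $\alpha\otimes n_i$ lies in $R_i$ and has a bar that is not in
  $F$. Such a bar lies in no other $R_j$. If there were four ridges, then some
  nontrivial combination $n$ of the $n_i$ would be parallel to $F$, and yet the
  support of $\alpha\otimes n$ would not lie in $F$. This proves the claim.
  Each of $x$ and $y$ lies in one of the three ridges, and any two of these lie
  in a common facet. Again this contradicts $\varphi(T)=P$.

  Now let $|T|=d$. By the first claim the relative boundary of $\conv T$ lies
  in $\partial P$. If $\aff T$ meets the interior of $P$, this forces
  $P\cap\aff T=\conv T$.
\end{proof}

\begin{definition}
  A \emph{piece} of $P$ is a spanning set $\Pi\subseteq V$ such that $\conv\Pi$
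  is basic, the endpoints of each of its edges are related by $\approx$, and
  each of its non-simplex facets lies in $\partial P$.
\end{definition}

For example, a clique of $d+1$ affinely independent vertices is a piece. If $P$
is cut into $P_1$ and $P_2$, then all sections and pieces of $P_i$ are sections
and pieces of $P$, by Proposition~\ref{prop:cut} and Lemma~\ref{lem:clique}.

\begin{lemma}\label{lem:hyp}
  Let $F_0,\dots,F_d$ be facets of $P$. Suppose that for all $a\ne b$ there is
  a vertex $v_{ab}=v_{ba}$ that lies in $F_c$ exactly for $c\notin\{a,b\}$.
  Then these vertices form a piece whose convex hull is a hypersimplex.
\end{lemma}

\begin{proof}
  Let $x_c$ be an affine function that is nonnegative on $P$ and defines $F_c$.
  The matrix of the values of $x_a,x_b,x_c$ at $v_{ab},v_{bc},v_{ac}$ is
  nonsingular, since its determinant has two nonzero terms and they have the
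  same sign. Hence the vectors $(x_c(v_{ab}))_c$ span $\R^{d+1}$, and we can
  use $x_0,\dots,x_d$ as homogeneous coordinates. In these coordinates $v_{ab}$
  lies in the relative interior of an edge of the standard simplex. The
  non-simplex facets of the hypersimplex lie in the $F_c$. Finally, $v_{ab}$
  and $v_{ac}$ lie in a face of $P$ on which $d-2$ of the coordinates vanish,
  so $v_{ab}\approx v_{ac}$.
\end{proof}

\subsection{Tight sets}

\begin{definition}
  A set $X\subseteq V$ is \emph{tight} if the framework on $X$ formed by all
  pairs $x\approx y$ is rigid in $\R^d$. Tightness in a face $F$ is defined in
  the same way, inside $\aff F$. A bracing is \emph{adapted} to $X$ if it
  contains the edges of $\conv(X\cap G)$ for every $2$-face $G$.
\end{definition}

By (R1), a tight set is either spanning or an affinely independent clique. In a
bracing adapted to $X$, the bars within $X\cap G$ resolve the loads of all pairs
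in $X\cap G$. So $X$ is tight if and only if the support of every load on $X$
lies in $X$. For nested sets $Y\subseteq X$ there is a bracing adapted to both.

\begin{lemma}\label{lem:restrict}
  Let $X$ be tight.
  \begin{enumerate}
  \item For every face $F$ of dimension at least $3$, the set $X\cap F$ is
    tight in $F$.
  \item If $T\subseteq X$ is a section, then $X\cap V_i$ is tight in $P_i$ for
    $i=1,2$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The support of a load on $X\cap F$ that is parallel to $F$ lies both in $X$
  and in $F$. This proves (1). For (2), take a bracing adapted to $T$ and $X$.
  It has $d|X|-\binom{d+1}2$ bars within $X$. These form two independent
  frameworks, on $X\cap V_1$ and on $X\cap V_2$, which meet in the complete
  graph on $T$. So both attain the upper bound in (R1).
\end{proof}

The next lemma removes the difficulties caused by large $2$-faces.

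\begin{lemma}\label{lem:polygon}
  Take a bracing adapted to $Y$, and the support of a load on $Y$. Let $C$ be a
  connected component of the graph obtained from this support by deleting $Y$.
  Then the bars of the support that meet $C$ do not all lie in one $2$-face.
\end{lemma}

\begin{proof}
  Suppose that they lie in the $2$-face $G$. As the bracing is adapted, $C$
  lies in one of the arcs into which $Y$ divides the boundary of $G$, and its
  neighbours in $Y$ are ends of this arc. So there are at most two such
  neighbours, and they are consecutive in the convex polygon $G'$ that they
  span with $C$. A vertex of $C$ carries no force and its bars are pairwise
  non-parallel, so it meets at least three bars of the support. Extend these
  bars to a triangulation of $G'$. It has two non-adjacent vertices of degree
  $2$, and one of them is in $C$. This is a contradiction.
\end{proof}

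\begin{proposition}\label{prop:apex}
  Let $X$ be tight, $F$ a face of dimension at least $3$, and $u\notin F$ a
  vertex. Then $Y=X\cap N[u]\cap F$ is tight in $F$.
\end{proposition}

\begin{proof}
  Take a bracing adapted to $Y$ and $X$, and a load on $Y$ parallel to $F$. Its
  support lies in $X$, in $F$, and in the $3$-faces containing $u$. Let
  $x\notin Y$ be a vertex of the support. Then $x\not\approx u$, so
  $K=\varphi(u,x)$ is a $3$-face, and all bars of the support at $x$ lie in
  $K\cap F$. A neighbour $x'\notin Y$ of $x$ in the support has
  $\varphi(u,x')=K$ as well. Since $K\cap F$ has dimension at most $2$, this
  contradicts Lemma~\ref{lem:polygon}.
\end{proof}

\begin{definition}
  A tight set $X$ is \emph{apex-free} if $X\cap N[u]\cap F$ is affinely
  independent for every $u\in X$ and every facet $F$ with $u\notin F$.
\end{definition}

In that case $X\cap N[u]\cap F$ is a clique, by Proposition~\ref{prop:apex}.
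Both properties then hold for every face $F$ that does not contain $u$, since
such a face lies in a facet that does not contain $u$.

\begin{proposition}\label{prop:common}
  Let $X$ be tight and apex-free, let $T\subseteq X$ be a nonempty clique, and
  put $Y=X\cap\bigcap_{t\in T}N[t]$. Take a bracing adapted to $Y$ and $X$.
  Then every bar in the support of a load on $Y$ joins two vertices of $Y$ or
  lies in a $3$-face containing $T$. In particular, $Y$ is tight if $T$ lies in
  no $3$-face.
\end{proposition}

\begin{proof}
  The support lies in $X$ and, for each $t\in T$, in the $3$-faces containing
  $t$. Let $x\notin Y$ be one of its vertices, and put $T_x=T\cap N[x]\ne T$.
  For $t\in T\setminus T_x$ the face $\varphi(t,x)$ has dimension $3$ and
  contains all bars of the support at $x$. It also contains every $s\in T_x$.
  Indeed, otherwise $X\cap N[s]\cap\varphi(t,x)$ would be a clique containing
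  $t$ and $x$. So the face
  \[
    G_x=\bigcap_{t\in T\setminus T_x}\varphi(t,x)
  \]
  contains $T_x$ and all bars of the support at $x$. If $\dim G_x=3$, then
  $G_x\supseteq T$, as required.

  Suppose that $\dim G_x\le2$, and let $x'\notin Y$ be a neighbour of $x$ in
  the support. If $G_{x'}$ had dimension $3$, it would contain $T$ and $x$, and
  thus be equal to $G_x$. Hence $\dim G_{x'}\le2$. From $x'\in G_x$ and
  $x\in G_{x'}$ we get $T_x=T_{x'}$, and then $\varphi(t,x)=\varphi(t,x')$ for
  all $t\in T\setminus T_x$. So $G_{x'}=G_x$. Thus $G_x$ is constant on the
  component of $x$, which contradicts Lemma~\ref{lem:polygon}.
\end{proof}

\section{Elementary $4$-Polytopes}

In this section $d=4$. We first show that a proper spanning tight set contains
a section. Then we determine the polytopes without sections, beginning with the
$2$-simplicial ones and deducing the general case by polarity.

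\subsection{Finding a section}

\begin{lemma}\label{lem:planar}
  Let $Q$ be a $3$-polytope, and $Z$ a finite spanning set of points on its
  edges. Suppose that the pairs of points of $Z$ that lie in a common $2$-face
  form a rigid framework. Triangulate $\conv(Z\cap G)$ for each $2$-face $G$,
  using all points of $Z\cap G$. Then the resulting segments divide
  $\partial Q$ into regions each of which is bounded by three segments.
\end{lemma}

\begin{proof}
  The segments resolve the same loads as the given pairs. So they form a simple
  plane graph with at least $3|Z|-6$ edges.
\end{proof}

\begin{proposition}\label{prop:proper}
  Every spanning tight set $X\ne V$ contains a section.
\end{proposition}

\begin{proof}
  Choose an edge $xc$ of $P$ with $x\in X$ and $c\notin X$, and put
  $Y=X\cap N[x]$. By (R1), $Y$ is spanning. In a bracing adapted to $X$, the
  support of a load on $Y$ lies in $X$ and in the facets containing $x$.
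  Distribute its bars among these facets. A vertex outside $N[x]$ lies in at
  most one of them, so the bars given to a facet $K$ resolve a load on
  $Y\cap K$ that is parallel to $K$. Now $X\cap K$ is tight in $K$. If it spans
  $K$, then so does $Y\cap K$, by (R1). If not, it is a clique and equals
  $Y\cap K$. In both cases the pairs in $Y\cap K$ resolve that load.

  Hence the pairs in $Y$ that lie in a common facet with $x$ form a rigid
  framework. By (R2), the projection $Z$ of $Y\setminus x$ to the vertex figure
  $Q=P/x$ satisfies the hypothesis of Lemma~\ref{lem:planar}.

  The vertex of $Q$ given by $c$ is not in $Z$. So it lies inside one of the
  regions, which is bounded by a triangle $t$. This triangle does not lie in a
  $2$-face of $Q$, since one of the two regions it would bound contains no
  vertex of $Q$ and the other contains points of $Z$. Therefore the plane of
  $t$ meets $Q$ exactly in $t$, and $Z$ lies in a closed half-space bounded by
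  this plane.

  Let $y,y'\in Y$ project to two corners of $t$. We claim that $y\approx y'$.
  This is clear if the corners lie on a common edge of $Q$. Otherwise they span
  a chord of a $2$-face $K/x$, and $Z$ has no point on one side of this chord.
  If $|X\cap K|=3$, then $X\cap K$ is a clique. If $|X\cap K|>3$, apply
  Lemma~\ref{lem:planar} to $K$ and $X\cap K$, drawing all segments from $x$ to
  $Y\cap K$. Then $xy$ and $xy'$ are consecutive around $x$, so $yy'$ is a
  segment too. This proves the claim.

  Thus $x$ and the three vertices that project to the corners of $t$ form an
  affinely independent clique that lies in no facet. By
  Lemma~\ref{lem:clique}, it is a section.
\end{proof}

\subsection{Polytopes without sections}

\begin{lemma}\label{lem:prime}
  Suppose that $P$ has no section and is not a pyramid.
  \begin{enumerate}
  \item $V$ is the only spanning tight set, and it is apex-free.
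  \item $P$ has no clique of five affinely independent vertices, and no simple
    vertex.
  \item $P$ is $2$-simple.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The first statement is Proposition~\ref{prop:proper}. If $N[u]\cap F$ is
  affinely dependent for a facet $F\not\ni u$, then it is tight and spanning in
  $F$. Adding $u$ gives a spanning tight set, by (R2), and so $P$ is a pyramid.
  This proves (1). A clique as in (2) would be a spanning tight set, making $P$
  a simplex. A simple vertex and its neighbours form such a clique.

  Now let the edge $uv$ lie in $m\ge4$ facets. Choose a vertex $x_i\ne u,v$ in
  each of the $m$ ridges containing $uv$. By Proposition~\ref{prop:common},
  each bar in the support of the load of $x_ix_j$ lies in a facet containing
  $uv$ or forms a clique with $u$ and $v$. Since there are no sections, it lies
  in a facet containing $uv$ in either case.

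  On the other hand, regard these $m$ facets as rigid bodies hinged along the
  $m$ ridges. The $m$ angular velocities at the hinges are subject to only
  three linear conditions, since all hinges contain $uv$. So there is a motion
  with a nonzero angular velocity. It is not an infinitesimal isometry on
  $\{u,v,x_1,\dots,x_m\}$, because each of the facets is spanned by its points
  in this set. Hence it changes some distance $|x_i-x_j|$, while preserving all
  bars in these facets. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:core}
  If $P$ is $2$-simplicial, has no section and is not a pyramid, then $P$ is a
  hypersimplex.
\end{proposition}

\begin{proof}
  Here $\approx$ is adjacency or equality, and the only bracing is the graph of
  $P$. Two non-adjacent vertices lie in at most one common facet.

  \emph{Step 1: a vertex of degree six.}
  Since $f_1=4f_0-10$, some vertex $w$ has degree at most $7$. By
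  Lemma~\ref{lem:prime} its vertex figure is a simple $3$-polytope other than a
  tetrahedron, hence a triangular prism. Denote the neighbours of $w$ by
  $a_1,a_2,a_3,b_1,b_2,b_3$, where the $a_i$ and the $b_i$ give the two
  triangles and $a_i$ is adjacent to $b_i$. Let $K_{ij}$ be the facet
  containing $w,a_i,a_j,b_i,b_j$.

  For $i\ne j$ the vertices $a_i$ and $b_j$ are not adjacent. Indeed, suppose
  that $a_1\approx b_2$. Then the clique $N[b_2]\cap K_{13}$ contains $a_1$ and
  $b_3$. So $\{w,a_1,b_1,b_2,b_3\}$ is an affinely independent clique, contrary
  to Lemma~\ref{lem:prime}.

  \emph{Step 2: the load of a diagonal.}
  Let $S$ be the support of the load of $a_3b_2$. It lies in $K=K_{23}$. Let
  $I$ be the set of vertices of $S$ outside $N[w]$. This set is not empty. To
  see this, note that the five points $w,a_2,a_3,b_2,b_3$ have a unique affine
  dependency $\alpha$ up to scaling. The only linear relation among the loads
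  of their ten pairs has coefficients $\alpha_x\alpha_y$, so it involves the
  non-edge $a_2b_3$.

  We have $a_3\in N[a_1]$ and $b_2\in N[b_1]$, and the set $N[a_1]\cap N[b_1]$
  is spanning. So the load of $a_3b_2$ is the sum of a load on $N[a_1]$ and a
  load on $N[b_1]$. By Lemma~\ref{lem:star}, each bar of $S$ lies in a facet
  containing $a_1$ or $b_1$.

  Let $x\in I$. Since $N[a_1]\cap K$ is a clique containing $w$, the vertex $x$
  is not adjacent to $a_1$. Likewise it is not adjacent to $b_1$. Thus the bars
  of $S$ at $x$ lie in at most two facets other than $K$, and each of these
  meets $K$ in at most a triangle. Any three edges of $K$ at $x$ are linearly
  independent, and $x$ carries no force. So there are exactly four bars of $S$
  at $x$. Two of them lie in the triangle $K\cap\varphi(x,a_1)$, which we call
  the \emph{$a$-triangle} of $x$. The other two lie in the \emph{$b$-triangle}
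  $K\cap\varphi(x,b_1)$. The coefficients of the four bars alternate in sign
  around $x$, so the two bars in one triangle have opposite signs.

  \emph{Step 3: $I$ is a single vertex.}
  An $a$-triangle is the $a$-triangle of each of its corners in $I$. Three
  signs cannot be pairwise opposite, so it has a corner in $N[w]$. This corner
  is not $w$. It is not $b_j$ with $j\in\{2,3\}$, since
  $\varphi(a_1,b_j)=K_{1j}$ does not meet $I$. So it is $a_2$ or $a_3$.

  The facet $\varphi(x,a_1)$ does not contain $w$, and only one of the three
  facets at the edge $a_1a_2$ avoids $w$. Hence at most one $a$-triangle
  contains $a_2$. In the same way, at most one contains $a_3$. The
  corresponding statements hold for $b$-triangles.

  Suppose that $|I|>1$. Then no $a$-triangle contains both $a_2$ and $a_3$,
  since it would be the only $a$-triangle. So every $a$-triangle has exactly
  two corners in $I$, and the same is true for $b$-triangles. The two triangles
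  of a vertex have no common edge. Therefore $I$ is a $4$-cycle whose edges lie
  alternately in $a$-triangles and $b$-triangles. Contracting $a_2a_3$ and
  $b_2b_3$ gives two adjacent vertices, each joined to all of $I$. So the graph
  of $K$ has a $K_5$ minor, which is impossible.

  \emph{Step 4: the hypersimplex.}
  Write $I=\{z_{23}\}$. Its two triangles are $z_{23}a_2a_3$ and
  $z_{23}b_2b_3$. Thus $z_{23}$ lies in a facet $F_a$ that contains
  $a_1,a_2,a_3$ but not $w$, and in a facet $F_b$ that contains $b_1,b_2,b_3$
  but not $w$. By $2$-simplicity there is only one facet of each kind. So by
  symmetry every $K_{ij}$ has a vertex $z_{ij}\notin N[w]$ in $F_a\cap F_b$.

  Two of the facets $K_{ij}$ meet only within $N[w]$. Moreover,
  $a_i\notin F_b$ and $b_i\notin F_a$, since $\varphi(a_i,b_j)=K_{ij}$ for
  $i\ne j$. Hence each of the ten vertices $w,a_i,b_i,z_{ij}$ lies in exactly
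  three of the facets $K_{12},K_{13},K_{23},F_a,F_b$, and all ten triples
  occur. By Lemma~\ref{lem:hyp} these vertices form a piece that spans a
  hypersimplex. This set is tight by (R3), so it is all of $V$.
\end{proof}

\begin{proposition}\label{prop:four}
  An elementary $4$-polytope without a section is a pyramid or a hypersimplex.
\end{proposition}

\begin{proof}
  Assume that $P$ is not a pyramid. By Lemma~\ref{lem:prime} its polar
  $P^\Delta$ is $2$-simplicial, and it is elementary.

  \emph{Step 1: every section $T$ of $P^\Delta$ cuts off a simplex.}
  Choose the origin outside $\aff T$. The vertices in $T$ correspond to four
  facets of $P$ whose hyperplanes meet in a point $c\notin P$, the pole of
  $\aff T$. They bound a simplicial cone with apex $c$ that contains $P$. Each
  triangle of $T$ lies in a facet of $P^\Delta$, so each of the four rays of
  the cone contains a vertex of $P$. These four vertices form an affinely
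  independent clique. Hence they lie in a facet $S$, which must be their convex
  hull.

  Every ray of the cone from $c$ meets $S$. Either all these rays enter $P$ in
  $S$, or all of them leave $P$ in $S$. In the first case $S$ is the only facet
  that $c$ is beyond, and in the second it is the only facet that $c$ is
  beneath. In both cases one open side of $\aff T$ contains just one vertex of
  $P^\Delta$.

  \emph{Step 2: $P$ is a truncation.}
  Cut $P^\Delta$ along sections as long as possible. The resulting cells are
  $2$-simplicial, so they are pyramids or hypersimplices by
  Proposition~\ref{prop:core}. They are arranged in a tree, and by Step~1 every
  edge of the tree ends in a leaf that is a simplex. Thus $P^\Delta$ arises
  from a single cell $B$ by pseudo-stacking above some of its tetrahedral
  facets.

  Place the origin inside $B$ and let $R=B^\Delta$. Then $P$ arises from $R$ by
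  cutting off some simple vertices, with one hyperplane for each, and no
  hyperplane cuts off a second vertex. Every ridge of $B$ lies in
  $\partial P^\Delta$, so every edge of $R$ meets $P$. In particular, no
  cutting hyperplane passes through a vertex of $R$ that is cut off by another
  one.

  Let $cc'$ be an edge of $R$, where $c$ is cut off by a hyperplane that meets
  this edge in $y$. Then $y\in P$. We claim that either $y=c'$, or $c'$ is cut
  off by a hyperplane that also passes through $y$. Otherwise $y$ lies on
  exactly three facets of $R$ and on exactly one cutting hyperplane. Then $y$
  is a simple vertex of $P$, contrary to Lemma~\ref{lem:prime}.

  \emph{Step 3: the cases.}
  If $B$ is a hypersimplex, then its five non-simplex facets give five affinely
  independent, pairwise adjacent vertices of $R$. None of them is cut off, so
  they form a clique in $P$, which is excluded. Hence $B$ and $R$ are pyramids.
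  If an apex of $R$ is not cut off, then all cutting hyperplanes pass through
  it, and $P$ is a pyramid. So every apex is cut off, and is therefore simple.
  It follows that $R$ is a simplex and that all its vertices are cut off. The
  two cuts on each edge meet in an interior point, so $P$ is a hypersimplex.
\end{proof}

\begin{corollary}\label{cor:four}
  Let $X$ be a spanning tight set in an elementary $4$-polytope. Then $X$ is a
  piece, or it contains a section that has points of $X$ strictly on both
  sides. In particular, $X$ contains a piece.
\end{corollary}

\begin{proof}
  We use induction on $|V|$. If $X=V$, apply Proposition~\ref{prop:four}.
  Otherwise $X$ contains a section by Proposition~\ref{prop:proper}. If $X$
  lies in one of the two parts $P_i$, then it is tight there by
  Lemma~\ref{lem:restrict}, and we apply the induction hypothesis to $P_i$. The
  last statement follows by induction on $|X|$, again with
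  Lemma~\ref{lem:restrict}.
\end{proof}

\section{Higher Dimensions and Results}

We now show that pieces can be extended from a facet to the whole polytope.
This yields a piece in every elementary polytope, and the main theorems follow.

\subsection{Extending pieces}

Let $P$ be an elementary $d$-polytope with $d\ge5$.

\begin{lemma}\label{lem:pyr}
  Let $\Pi$ be a piece of a facet $F$, and let $u\notin F$ be a vertex with
  $\Pi\subseteq N[u]$. Then $\Pi\cup u$ is a piece of $P$.
\end{lemma}

\begin{proof}
  Let $H$ be a non-simplex facet of $\conv\Pi$. It lies in a ridge $F\cap F'$
  of $P$, and we only have to show that $u\in F'$. Take a nonzero
  $\alpha\in\Dep(H)$, and a bracing that contains all bars from $u$ to $N[u]$.
  The bars $uy$, with coefficients $\alpha_y$, resolve the load with forces
  $\alpha_y(u-y)$ at the vertices $y$ of $H$ and no force at $u$.

  Fix $y_0\in H$. This load differs from $\alpha\otimes(u-y_0)$ by a load on
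  $H$ parallel to $F$. Also, $u-y_0$ is the sum of a vector parallel to $F$ and
  a vector parallel to $F'$. So the support lies in $F\cup F'$, and therefore
  $u\in F'$.
\end{proof}

\begin{lemma}\label{lem:extend}
  Let $X$ be tight and apex-free. Let $\Pi\subseteq X$ be a piece of a facet
  $F_0$, and suppose that $\conv\Pi$ is a hypersimplex. Then $X$ contains a
  piece of $P$ whose convex hull is a hypersimplex.
\end{lemma}

\begin{proof}
  Write $\Pi=\{v_{ab}\mid 1\le a<b\le d\}$ and
  $\Pi_e=\{v_{ab}\mid e\notin\{a,b\}\}$. The set $\Pi_e$ spans a non-simplex
  facet of $\conv\Pi$, so it lies in a ridge $F_0\cap F_e$ of $P$. Let
  $x_0,\dots,x_d$ be affine functions that are nonnegative on $P$ and define
  $F_0,\dots,F_d$. They are linearly independent, because $x_1,\dots,x_d$ are
  independent on $F_0$. Let $G_{ab}$ be the face of $P$ on which all of them
  vanish except possibly $x_0,x_a,x_b$. It has dimension at most $2$. Define
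  $L_a$ in the same way, with $x_0,x_a$ as the exceptions.

  \emph{Step 1: $\Dep(\Pi)$ is the sum of any three of the spaces
  $\Dep(\Pi_e)$.}
  Equivalently, a function $f$ on $\Pi$ that is affine on each of
  $\Pi_1,\Pi_2,\Pi_3$ is affine. We may assume that $f=0$ on $\Pi_1$. Since
  $d\ge5$, the set $\Pi_1\cap\Pi_2$ spans a hyperplane of $\aff\Pi_2$. So $f$
  is a multiple of $x_1$ on $\Pi_2$, and likewise on $\Pi_3$. The two factors
  agree, as one sees at $v_{14}$. The claim follows because
  $\Pi=\Pi_1\cup\Pi_2\cup\Pi_3$.

  \emph{Step 2: normal loads.}
  Fix a bracing adapted to $X$, and a vector $n\ne0$ orthogonal to $F_0$. For
  $\alpha\in\Dep(\Pi_e)$ the support of $\alpha\otimes n$ lies in
  $F_0\cup F_e$, as in the previous proof. By Step~1, for every
  $\alpha\in\Dep(\Pi)$ each bar in the support of $\alpha\otimes n$ lies in
  $F_0$ or in all but at most two of $F_1,\dots,F_d$. Thus it lies in $F_0$ or
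  in some $G_{ce}$. Its endpoints belong to $X$.

  \emph{Step 3: every $L_a$ meets $X$.}
  Suppose that $L_a\cap X=\emptyset$, and fix $b\ne a$. Give the vertices $p$
  of $G_{ab}$ the velocities
  \[
    m(p)=x_0(p)\nabla x_a-x_a(p)\nabla x_0
  \]
  of an infinitesimal rotation, and keep all other vertices fixed. We check
  that this preserves the length of every bar $pq$ described in Step~2. Only
  the case $p\in G_{ab}$, $q\notin G_{ab}$ needs attention, and there
  \[
    \langle m(p),p-q\rangle=x_a(p)x_0(q)-x_0(p)x_a(q).
  \]
  This vanishes if $pq\subseteq F_0$. If $pq\subseteq G_{ce}$, then
  $p\notin L_a$ forces $\{c,e\}\cap\{a,b\}=\{b\}$, so that $x_a(p)=x_a(q)=0$.

  Hence no load $\alpha\otimes n$ does any work against this motion. But
  $v_{ab}$ is the only point of $\Pi$ that moves, and its velocity is a nonzero
  multiple of $n$. Since $\Pi\setminus v_{ab}$ still spans $F_0$, some
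  $\alpha\in\Dep(\Pi)$ is nonzero at $v_{ab}$. This is a contradiction.

  \emph{Step 4: the new vertices.}
  Choose $v_{0a}\in L_a\cap X$. If $x_a(v_{0a})=0$, then $v_{0a}$ lies in every
  $G_{bc}$ but not in $F_0$, and $\Pi\subseteq N[v_{0a}]\cap F_0$. If
  $x_0(v_{0a})=0$, then $v_{0a}\notin F_a$, and for $b,c\ne a$ the vertices
  $v_{0a}$ and $v_{bc}$ lie in a face on which only $x_a,x_b,x_c$ can be
  nonzero. So $\Pi_a\subseteq N[v_{0a}]\cap F_a$. Both cases are impossible, as
  $X$ is apex-free. Now Lemma~\ref{lem:hyp} applies.
\end{proof}

\begin{proposition}\label{prop:piece}
  In an elementary polytope of dimension $d\ge4$, every spanning tight set $X$
  contains a piece.
\end{proposition}

\begin{proof}
  We use induction on $d$. The case $d=4$ is Corollary~\ref{cor:four}. Let
  $d\ge5$, and assume that $X$ is a minimal spanning tight set.

  If $X$ is not apex-free, then some set $X\cap N[u]\cap F$ with $u\in X$ is
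  tight and spanning in a facet $F\not\ni u$, by Proposition~\ref{prop:apex}.
  It contains a piece of $F$, and Lemma~\ref{lem:pyr} finishes the proof. So
  let $X$ be apex-free.

  For $v\in X$ the set $X\cap N[v]$ is spanning, by (R1). If all these sets are
  tight, then $X$ is a clique by minimality, and any $d+1$ affinely independent
  points of $X$ form a piece. By Lemmas~\ref{lem:star} and~\ref{lem:restrict},
  this happens if $X\cap K$ is affinely independent for every $3$-face $K$.

  We may therefore assume that $X\cap E$ is affinely dependent for some
  $4$-face $E$. Choose a minimal set $X'\subseteq X\cap E$ that is affinely
  dependent and tight in $E$, and apply Corollary~\ref{cor:four} to it.

  Suppose first that a section $T\subseteq X'$ of $E$ has points of $X'$ on
  both sides. The two parts of $X'$ are tight in $E$, so by minimality they are
  affinely independent cliques $T\cup x$ and $T\cup y$. The clique $T$ lies in
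  no $3$-face. By Proposition~\ref{prop:common}, the set
  $X\cap\bigcap_{t\in T}N[t]$ is tight. It contains the dependent set $X'$, so
  it is spanning and equals $X$. For any $v\in X$ we can now apply
  Proposition~\ref{prop:common} to the clique $T\cup v$. It shows that
  $X\cap N[v]$ is tight, and we are done as before.

  Otherwise $X'$ is a piece of $E$ whose convex hull is not a simplex. It is
  not a pyramid either, since its base would lie in a $3$-face and $X$ is
  apex-free. So it is a hypersimplex. Choose faces
  $E=E_4\subset E_5\subset\dots\subset E_d=P$ with $\dim E_k=k$. Each set
  $X\cap E_k$ is tight and apex-free in $E_k$. Applying Lemma~\ref{lem:extend}
  to $E_5,\dots,E_d$ in turn gives a piece of $P$ in $X$.
\end{proof}

\subsection{Conclusions}

\begin{theorem}\label{thm:structure}
  A $d$-polytope, $d\ge4$, is elementary if and only if repeated cuts along
  sections divide it into iterated pyramids over $3$-polytopes and iterated
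  pyramids over hypersimplices.
\end{theorem}

\begin{proof}
  Basic polytopes are elementary. By Proposition~\ref{prop:cut}, $g_2$ is
  additive under cuts, and both parts of a cut have fewer vertices than the
  original polytope. So it suffices to show that an elementary polytope $P$
  without sections is basic.

  The set $V$ is tight by (R3), so it contains a piece $\Pi$. The non-simplex
  facets of $\conv\Pi$ lie in $\partial P$ by definition. The simplex facets
  are cliques, so they lie in $\partial P$ by Lemma~\ref{lem:clique}. Hence
  $P=\conv\Pi$.
\end{proof}

We can now prove Kalai's conjecture.

\begin{theorem}\label{thm:colour}
  The graph of every elementary $d$-polytope is $(d+1)$-colourable.
\end{theorem}

\begin{proof}
  For $d\le2$ this is clear, and for $d=3$ it is the four colour theorem. Let
  $d\ge4$. We use induction on the number of vertices.

  If $P$ has a section $T$, colour the graphs of $P_1$ and $P_2$. In both
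  graphs $T$ induces a complete subgraph, so after permuting colours the two
  colourings agree on $T$. By Proposition~\ref{prop:cut} they combine to a
  colouring of the graph of $P$.

  Otherwise $P$ is basic. A $3$-polytope needs at most four colours. A
  hypersimplex of dimension $m$ is properly coloured by giving $v_{ab}$ the
  colour $a+b$ modulo $m+1$. Taking a pyramid raises both the dimension and the
  number of colours by one.
\end{proof}

\begin{remark}
  The simplex shows that $d+1$ colours can be necessary. The use of the four
  colour theorem is essential: applied to $(d-3)$-fold pyramids,
  Theorem~\ref{thm:colour} for any single $d\ge3$ implies it.
\end{remark}

\begin{remark}
  The four colour theorem also applies to a bracing of a $3$-polytope. So the
  same proof shows that every elementary $d$-polytope has a
  $(d+1)$-colourable bracing. We make no claim about arbitrary bracings.
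\end{remark}

\end{document}
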